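\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\bE}{{\bf E}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cD}{{\cal D}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\re}{{\rm e}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\tri}{|\!|\!|}
\newcommand{\im}{\operatorname{Im}}

\title{Quantum diffusion from a local law\\ for a single resolvent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Erd\H os, Salmhofer and Yau on the Schr\"odinger equation in $\R^d$, $d\ge3$, with a Poisson potential of small strength $\la$. On the scales $t\sim\la^{-2-\kappa}$, $x\sim\la^{-2-\kappa/2}$, the expected Wigner distribution converges to a solution of the heat equation, for every initial state in $L^2$ and without averaging in time. The proof works for all $0<\kappa<1/10$. The original range in $d=3$ was $\kappa<1/370$.

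No perturbation series is used. One integration by parts in the Heisenberg equation expresses the collision term through the kernel of a single resolvent, and a concentration bound for this kernel yields the Boltzmann equation up to the diffusive time.
\end{abstract}

\section{Introduction}

A particle in a weakly disordered medium gradually forgets its direction, and after many collisions its density spreads like heat. The microscopic dynamics forgets nothing, since the obstacles are frozen and the motion is reversible. A derivation of diffusion must therefore show that returns to obstacles visited earlier have little effect. For a classical particle in a weak random force field this was done by Kesten and Papanicolaou \cite{KP} and, on a longer time scale, by Komorowski and Ryzhik \cite{KR}.

The quantum problem concerns the equation
\begin{equation}\label{sch}
 i\partial_t\psi_t=H\psi_t,\qquad H=H_0+\la V,
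\end{equation}
where $H_0$ is the kinetic energy and $V$ is a stationary random potential. Collisions occur at rate $\la^2$. For times of order $\la^{-2}$ the limiting dynamics is a linear Boltzmann equation. Spohn \cite{Sp} proved this for small $\la^2t$, and Erd\H os and Yau \cite{EY} for any fixed $\la^2t$. Erd\H os, Salmhofer and Yau \cite{ESY,ESY2} reached times $\la^{-2-\kappa}$, when the number of collisions diverges, and obtained the heat equation. They expand the propagator to an order exceeding $\la^{-\kappa}$ and estimate all the resulting Feynman graphs. Hern\'andez \cite{H1} gave another derivation, for $d\ge2$, from wave packets and an approximate semigroup property; it also requires estimates on diagrams. Bruned and Clarisse \cite{BC} have recast the integration scheme of \cite{ESY} as a cutting algorithm on graphs.

The work closest to ours is that of Black, Drogin and Hern\'andez \cite{BDH1,BDH2}; see also the notes \cite{H2}. They treat the lattice model with Gaussian disorder without diagrams. They first prove a \emph{local law}, which says that the entries of $G=(H-z)^{-1}$ are nearly deterministic for $\im z=\la^{2+\kappa}$. Following \cite{EKYY}, they then analyze a second self-consistent equation, for products $GAG^*$. This gives a diffusive profile for the resolvent and time-averaged bounds for the propagator, but no scaling limit at a given time. For the model on $\Z^3$, Gao \cite{Gao} has proposed a proof of diffusion at fixed small $\la$ in an interval of energies, resting on recent finite volume estimates. That preprint also refers to new fixed-time results at weak coupling, which we have not seen.

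We prove here the theorem of \cite{ESY} in its original setting. The main observation is that \emph{the local law alone implies the Boltzmann equation}, at fixed times and with an error that is still small after $\la^{-\kappa}$ collisions. Thus we need neither graphs nor an analysis of $GAG^*$. Our proof of the local law follows the plan of \cite{BDH2}, which we shorten and adapt to a Poisson potential in the continuum. Apart from textbook analysis, we quote only the Mecke formula, the Poincar\'e inequality for Poisson processes and the matrix Bernstein inequality.

\section{Statement of the main result}

\subsection{Notations}

We keep the units of \cite{ESY}. The Fourier transform is $\wh f(p)=\int\re^{-2\pi ip\cdot x}f(x)\rd x$. A function $a(p)$ also denotes the corresponding Fourier multiplier, and $U_\xi$ is multiplication by $\re^{2\pi i\xi\cdot x}$. The scalar product $(\cdot\,,\cdot)$ is linear in its second argument, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. In \eqref{sch} we take
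\[
 H_0=e(p):=\tfrac12p^2,\qquad V(x)=\sum_jv_jB(x-y_j).
\]
Here $B$ is a real, radial Schwartz function with $0\in\operatorname{supp}\wh B$. The points $y_j$ form a Poisson process of unit density in $\R^d$, $d\ge3$. The real weights $v_j$ are i.i.d., independent of the points, and satisfy
\begin{equation}\label{mom}
 \bE v=0,\qquad \bE v^2=1,\qquad \bE v^{2d}<\infty .
\end{equation}
By the Borel--Cantelli lemma $V$ almost surely grows at most linearly. Hence $H$ is essentially self-adjoint on $C_c^\infty$, by the Faris--Lavine theorem \cite[Section X.5]{RS}. The Wigner transform and its rescaling are
\[
 W_\psi(x,p)=\int\re^{2\pi ip\cdot y}\,\overline{\psi(x+\tfrac y2)}\,\psi(x-\tfrac y2)\rd y,
 \qquad W^\e_\psi(X,p)=\e^{-d}W_\psi(X/\e,p).
\]

Let $\langle a\rangle_e$ be the mean value of $a$ on the sphere $\{e(p)=e\}$, and let $\langle a\rangle$ be the radial function $p\mapsto\langle a\rangle_{e(p)}$. The collision operator
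\begin{equation}\label{coll}
 \cL a(p)=2\pi\int|\wh B(p-q)|^2\,\delta(e(q)-e(p))\,[a(q)-a(p)]\rd q
\end{equation}
generates a jump process on each sphere. In particular $\re^{\tau\cL}$ contracts the supremum norm. By symmetry it also preserves $\langle a\rangle$. If $Y$ is a homogeneous harmonic polynomial of degree $\ell$, the Funk--Hecke formula gives
\begin{gather}
 \cL\big(\varphi(e)Y\big)=-\gamma_\ell(e)\,\varphi(e)Y,\label{FH}\\
 \gamma_\ell(e)=2\pi(2e)^{\frac d2-1}\int_{S^{d-1}}\big|\wh B\big(\sqrt{2e}\,(n-n_0)\big)\big|^2\big[1-Q_\ell(n\cdot n_0)\big]\rd n .\nonumber
\end{gather}
Here $n_0$ is a unit vector and $Q_\ell$ is the Gegenbauer polynomial with $Q_\ell(1)=1$. For $\ell\ge1$ we have $Q_\ell<1$ on $[-1,1]$ except at finitely many points. Since $0\in\operatorname{supp}\wh B$, the function $\gamma_\ell$ is then smooth and strictly positive on $(0,\infty)$. The diffusion constant of \cite{ESY} is the integrated autocorrelation of the velocity $p/2\pi$:
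\begin{equation}\label{De}
 D_e=\frac1{(2\pi)^2d}\int_0^\infty\langle p\cdot\re^{\tau\cL}p\rangle_e\rd\tau=\frac{2e}{(2\pi)^2d\,\gamma_1(e)} .
\end{equation}

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $d\ge3$, $0<\kappa<1/10$ and $\e=\la^{2+\kappa/2}$. Let $\psi_t=\re^{-itH}\psi_0$ with $\psi_0\in L^2(\R^d)$ normalized, and let $\cO$ be a Schwartz function on $\R^d\times\R^d$. Let $f$ solve
\[
 \partial_Tf(T,X,e)=D_e\Delta_Xf(T,X,e),\qquad f(0,X,e)=\delta(X)\,\langle|\wh\psi_0|^2\rangle_e ,
\]
and, with $\cO_0=\cO(0,\cdot)$, put
\[
 r(\tau)=\int|\wh\psi_0|^2\;\re^{\tau\cL}\big(\cO_0-\langle\cO_0\rangle\big)\rd p .
\]
Then, for $t=\la^{-2-\kappa}T$ and $\la\to0$,
\begin{equation}\label{limit}
 \iint\cO\;\bE W^\e_{\psi_t}\rd X\rd p=\iint\cO(X,p)f(T,X,e(p))\rd X\rd p+r(\la^{-\kappa}T)+o(1),
\end{equation}
uniformly in $T\in[0,T_0]$ for any fixed $T_0$. Moreover, $r(\tau)\to0$ as $\tau\to\infty$.

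In particular $\bE W^\e_{\psi_t}$ converges weakly to $f(T,X,e(p))$, uniformly for $T$ in compact subsets of $(0,\infty)$. If $|\wh\psi_0|$ or $\cO_0$ is radial, then $r\equiv0$ and the convergence is uniform on $[0,T_0]$.
\end{theorem}

{\it Remark 1.} This is Theorem 2.2 of \cite{ESY}, with two corrections to its printed form. First, the initial datum is written there with $\int|\wh\psi_0|^2\delta(e-e(p))\rd p$. Since $f$ is integrated against ${\rm d}p$, this must be divided by $\int\delta(e-e(p))\rd p$ to give total mass one. Second, uniformity on $[0,T_0]$ is stated there without the term $r$. But at $T=0$ the left side of \eqref{limit} tends to $\int\cO_0|\wh\psi_0|^2$, which differs from the heat term by $r(0)$. So $r$ cannot be dropped near $T=0$. It describes the initial layer in which the direction of the momentum is randomized.

\smallskip
{\it Remark 2.} The conditions $\bE v^3=\bE v^5=0$ of \cite{ESY} are not needed. We have not optimized the exponent $1/10$.

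\subsection{Strategy of the proof}

It suffices to follow observables $A=U_\xi a(p)$. Write $B_y=B(\cdot-y)$. Integration by parts with respect to the Poisson process turns the potential term of the Heisenberg equation into
\[
 \la\,\bE\int{\rm d}y\;v\,\Big[(\psi_t^+,i[B_y,A]\psi_t^+)-(\psi_t,i[B_y,A]\psi_t)\Big],
\]
where the superscript $+$ means that one obstacle of weight $v$ has been added at $y$. The commutator $[B_y,A]$ is localized near $y$. So we need the scattered wave $\psi_t^+-\psi_t$ only near the obstacle that produced it. Its Laplace transform in time is exactly $-\la vG^+B_y\wt\psi$, where $\wt\psi$ is the transform of $\psi_t$. All returns to $y$ are contained in the kernel of $G^+$ near $(y,y)$.

The local law replaces this kernel by its free value, and the collision operator \eqref{coll} results. By Plancherel's theorem, an error $b$ in the kernel costs only $b\la^2t$ up to time $t$. The heat equation then follows from the Boltzmann equation with two explicit correctors.

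Section~\ref{sec:prep} collects the tools and replaces $H$ by a finite matrix. In Section~\ref{sec:main} we state the local law and the Boltzmann equation and deduce Theorem~\ref{main}. They are proved in Sections~\ref{sec:loc} and~\ref{sec:kin}, respectively.

\section{Preparations}\label{sec:prep}

\subsection{Parameters}

Throughout, $\la$ is small and
\[
 \La=\la^{-\kappa},\quad \eta=\la^2/\La,\quad K=\la^{-1/2}\La,\quad \beta=\la K,\quad P=\la^{-\delta},\quad L=\lceil\la^{-10}\rceil .
\]
Thus $\La$ is the number of collisions and $1/\eta$ is the time scale. The numbers $K$, $P$, $L$ will be cutoffs for the weights, the momenta and the positions. Our final errors are
\begin{equation}\label{small}
 \beta\La^4=\la^{\frac12-5\kappa},\qquad \beta^{1/2}\La=\la^{\frac14-\frac32\kappa},
\end{equation}
and both are positive powers of $\la$.

Constants $C$ may depend on all fixed data, including $\delta$, but not on $\la$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le CP^cY$ with an exponent $c$ that depends only on $d$. We fix $\delta=\delta(d,\kappa)>0$ so small that the finitely many factors $P^c$ below are negligible against the positive powers of $\la$ that they multiply. An event is \emph{overwhelming} if its complement has probability $O(\la^n)$ for every $n$, uniformly in any parameters.

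\subsection{Poisson processes}

Let $\omega$ be a Poisson process with finite intensity measure $\nu$. For a function $F(\omega)$ put $D_uF=F(\omega+\delta_u)-F(\omega)$. For bounded $F_u$ and $F$, the Mecke formula and the Poincar\'e inequality \cite[Theorems 4.1 and 18.7]{LP} state that
\begin{align}
 \bE\int F_u(\omega)\,(\omega-\nu)({\rm d}u)&=\bE\int D_uF_u\;\nu({\rm d}u),\label{mecke}\\
 \bE|F-\bE F|^2&\le\bE\int|D_uF|^2\,\nu({\rm d}u).\label{poinc}
\end{align}
The matrix Bernstein inequality \cite[Theorem 1.4]{Tr} states that independent, centered, Hermitian $N\times N$ matrices with $\|Z_j\|\le R$ and $\|\sum\bE Z_j^2\|\le\sigma^2$ satisfy $\bP(\|\sum Z_j\|\ge s)\le2N\exp(-s^2/(2\sigma^2+\frac23Rs))$. We need two standard consequences. The iteration used for the first is familiar from \cite{AS}.

\begin{lemma}\label{lem:poisson}
(i) Let $F$ be bounded and $\cD=(\int|D_uF|^2\rd\nu)^{1/2}+\sup_u|D_uF|$. Then $\bE|F-\bE F|^n\le C_n\bE\cD^n$ for $n=2,4,8,\dots$

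(ii) Let $Z(u)$ be Hermitian $N\times N$ matrices with $\|Z(u)\|\le R$ and $\|\int Z^2\rd\nu\|\le\sigma^2$. Then
\[
 \bP\Big(\Big\|\int Z\rd(\omega-\nu)\Big\|>s\Big)\le2N\exp\Big(-\frac{s^2}{2\sigma^2+2Rs}\Big).
\]
\end{lemma}

\begin{proof}
(i) The case $n=2$ is \eqref{poinc}. Assume $\bE F=0$. Since $\big|D_u|F|^{n/2}\big|\le n(|F|+\cD)^{n/2-1}|D_uF|$, applying \eqref{poinc} to $|F|^{n/2}$ gives
\[
 \bE|F|^n\le\big(\bE|F|^{n/2}\big)^2+n^2\,\bE(|F|+\cD)^{n-2}\cD^2 .
\]
By Young's inequality the last term is at most $\frac12\bE|F|^n+C_n\bE\cD^n$. Now use induction.

(ii) Take $n$ independent matrices, each equal to $Z(u)$ with probability $\nu({\rm d}u)/n$ and to $0$ otherwise, and center them. Bernstein's inequality applies with $2R$ and $\sigma^2$. As $n\to\infty$, the sum converges in law to $\int Z\rd(\omega-\nu)$.
\end{proof}

\subsection{Reduction to a finite matrix}

Identify the torus $\T=\R^d/L\Z^d$ with the box $[-L/2,L/2)^d$. Schwartz functions are periodized when they are used on $\T$. Let
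\[
 \Gamma=\{p\in\Z^d/L:|p|\le P\},\qquad \int_\Gamma{\rm d}p:=L^{-d}\sum_{p\in\Gamma}.
\]
Let $\cH\subset L^2(\T)$ be spanned by the plane waves with momenta in $\Gamma$, and let $\Pi$ be the projection onto $\cH$. Operators on $\cH$ are extended by zero to $L^2(\T)$. For such an operator $X$ we write $|X|_\infty=\sup_{x,x'}|X(x,x')|$ for the supremum of its kernel. Note that $|X|_\infty\le CP^d\|X\|$.

The pairs $u=(y_j,v_j)$ with $y_j$ in the box and $|v_j|\le K$ form a Poisson process $\omega$ with intensity $\nu({\rm d}u)={\bf 1}(|v|\le K)\rd y\,\bP({\rm d}v)$. By \eqref{mom},
\begin{equation}\label{m}
 m:=\bE\,v^2{\bf 1}(|v|\le K)=1-O(K^{-4}).
\end{equation}
The finite model is the following evolution in $\cH$:
\[
 V'=\int vB_y\,(\omega-\nu)({\rm d}u),\qquad H'=\Pi(H_0+\la V')\Pi,\qquad\psi'_t=\re^{-itH'}\Pi\psi_0 .
\]
Let $\Omega_0$ be the event that each of the $L^d$ unit cubes of the box contains at most $|\log\la|$ points of $\omega$. A cube contains $n$ or more points with probability at most $1/n!$, so $\Omega_0$ is overwhelming. On $\Omega_0$,
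\begin{equation}\label{Vsup}
 \|\la\,\partial^\alpha V'\|_\infty\le C_\alpha\,\beta\,|\log\la|\qquad\text{for every multi-index }\alpha .
\end{equation}

\begin{lemma}\label{lem:box}
Let $\psi_0,a\in C_c^\infty(\R^d)$, $\|\psi_0\|=1$ and $\Xi\in\R^d$. Let $\xi$ be a point of $\Z^d/L$ nearest to $\e\Xi$. Then, uniformly in $0\le t\le T_0/\eta$,
\[
 \bE(\psi_t,U_{\e\Xi}\,a(p)\psi_t)=\bE(\psi'_t,U_\xi\,a(p)\psi'_t)+o(1).
\]
\end{lemma}

\begin{proof}
We work on $\Omega_0$. Fix an integer $n\ge2/\delta$. By \eqref{Vsup}, $\la V'$ has operator norm at most $\frac12$ for each of the norms $\|w\|_{(j)}=\|(1+H_0)^jw\|$, $0\le j\le n$. Hence $\|(1+H')^nw\|$ and $\|w\|_{(n)}$ are comparable on $\cH$. The former is conserved, so $\|\psi'_t\|_{(n)}\le C$ for all $t$.

Let $\chi(x)=\chi_0(\la^4x)$, where $\chi_0$ is smooth, supported in the unit ball, equal to $1$ near $0$, and $0\le\chi_0\le1$. Then $\chi\psi'_t\in C_c^\infty(\R^d)$ and
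\begin{equation}\label{defect}
 (H-i\partial_t)\chi\psi'_t=[H_0,\chi]\psi'_t+\chi(1-\Pi)\la V'\psi'_t+\la(V-V')\chi\psi'_t .
\end{equation}
The first two terms have norms $O(\la^4)$ and $O(P^{-2n})=O(\la^4)$. For the third, write $V=V^\le+V^>$, where the two parts collect the obstacles with $|v_j|\le K$ and $|v_j|>K$, each with its mean subtracted. This is possible because $\bE v=0$. The difference $V^\le-V'$ consists of bumps centered outside the box, so $\bE\|\chi(V^\le-V')\|_\infty\le C/L$. The field $V^>$ is independent of $\omega$, and $\bE V^>(x)^2=(1-m)\|B\|^2$. Thus
\[
 \bE\|\la V^>\chi\psi'_t\|\le C\la K^{-2}=C\eta/\La .
\]
So the norm of \eqref{defect}, restricted to $\Omega_0$, has expectation $o(\eta)$. Since $\|\psi_0-\chi\Pi\psi_0\|\to0$, Duhamel's formula gives $\bE\|\psi_t-\chi\psi'_t\|\to0$. As $\|\psi_t\|=1$, it follows that also $\bE\|(1-\chi)\psi'_t\|^2\le1-\bE\|\chi\psi'_t\|^2\to0$.

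We may therefore replace both $\psi_t$ and $\psi'_t$ by $\chi\psi'_t$. On functions supported in $|x|\le\la^{-4}$, replacing $\e\Xi$ by $\xi$ and periodizing the convolution kernel of $a(p)$ change the quadratic form by $O(\la^{-4}/L)$.
\end{proof}

We record one identity. If $\xi\in\Z^d/L$ and $b$ is a function on $\Gamma$, extended by zero, then
\begin{equation}\label{avg}
 \int_\T B_y\,U_\xi\,b(p)\,B_y\rd y=U_\xi\int_\Gamma|\wh B(p-q)|^2\,b(q)\rd q .
\end{equation}
To check it, apply both sides to a plane wave. The $y$-integral forces the two factors $B_y$ to transfer opposite momenta.

\subsection{Integrals of the free resolvent}

The following elementary bounds are proved in the Appendix.

\begin{lemma}\label{lem:int}
Let $\zeta$ be a complex function of $q/|q|$ with $\im\zeta\ge\eta$. Then
\begin{equation}\label{one}
 \int_{|q|\le P}\frac{{\rm d}q}{|e(q)-\zeta|}\le CP^{d-2}|\log\la| .
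\end{equation}
If $\zeta$ is constant and $0<|k|\le2P$, then
\begin{equation}\label{two}
 \int_{|q|\le P}\frac{{\rm d}q}{|e(q)-\zeta|\,|e(q-k)-\zeta|}\prec\frac1{|k|}.
\end{equation}
Let $F$ range over a bounded subset of the Schwartz space. Then $I_F(\zeta)=\int F(q)(e(q)-\zeta)^{-1}\rd q$ extends continuously to functions $\zeta$ with $\im\zeta\ge0$, and
\begin{equation}\label{hold}
 |I_F(\zeta)|\le C,\qquad|I_F(\zeta)-I_F(\zeta')|\le C\sup|\zeta-\zeta'|^{1/2}.
\end{equation}
\end{lemma}

If a function and its Lipschitz constant are $O_\prec(\eta^{-3})$ on $|q|\le2P$, then its sum $\int_\Gamma$ and its integral over $|q|\le P$ differ by $O_\prec(\eta^{-3}/L)=O(\la^3)$. In particular, \eqref{one} and \eqref{two} also hold for $\int_\Gamma$ when $\zeta$ is constant.

\section{Proof of the Main Theorem}\label{sec:main}

The proof rests on two theorems about the finite model. For $z=E+i\eta$, $E\in\R$, let $G=(H'-z)^{-1}$ on $\cH$. Let $G^+=G+D_uG$ be the resolvent with the extra obstacle $u=(y,v)$. The law of $H'$ is translation invariant, so $\bar G:=\bE G$ is a Fourier multiplier $g_z(p)$.

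\begin{theorem}[Local law]\label{thm:loc}
(i) On an overwhelming event, for all $E\in\R$, $y\in\T$ and $|v|\le K$,
\[
 |G^+|_\infty\prec\La,\qquad|G^+-\bar G|_\infty\prec\beta\La^2 .
\]
(ii) Uniformly for $E,E'\in\R$ and for $F$ in a bounded subset of the Schwartz space,
\[
 \int_\Gamma F(q)g_z(q)\rd q-\int\frac{F(q)\rd q}{e(q)-E'-i0}\;\prec\;\beta\La^3+\min\{1,|E-E'|\}^{1/2}.
\]
\end{theorem}

The local law is used only to prove the second theorem.

\begin{theorem}[Boltzmann equation]\label{thm:kin}
Let $\xi\in\Z^d/L$ with $|\xi|\le\la^2$, and put $\mu_t(b)=\bE(\psi'_t,U_\xi b(p)\psi'_t)$. For $a\in C_c^\infty(\R^d)$ and $0\le t\le T_0/\eta$,
\[
 \mu_t(a)-\mu_0(a)-\int_0^t\mu_s\big(i\xi\cdot p\,a+\la^2\cL a\big)\rd s\;\prec\;\beta\La^4+\beta^{1/2}\La .
\]
By \eqref{small}, the left side tends to zero uniformly in $t$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{thm:kin}]
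Let $\wh\cO(\Xi,p)$ be the Fourier transform of $\cO$ in $X$. Then
\[
 \iint\cO\,W^\e_\psi\rd X\rd p=\int\big(\psi,U_{\e\Xi}\,\wh\cO(\Xi,p+\tfrac12\e\Xi)\psi\big)\rd\Xi ,
\]
and omitting the shift $\frac12\e\Xi$ costs $O(\e)$. By dominated convergence, \eqref{limit} follows if, for each fixed $\Xi$ and each bounded continuous $a$,
\begin{equation}\label{goal}
 \bE(\psi_t,U_{\e\Xi}a(p)\psi_t)=\int|\wh\psi_0|^2\Big[\re^{-4\pi^2|\Xi|^2D_{e(p)}T}\langle a\rangle+\re^{\La T\cL}\big(a-\langle a\rangle\big)\Big]\rd p+o(1)
\end{equation}
uniformly in $T=\eta t\in[0,T_0]$. Both sides are continuous in $\psi_0\in L^2$, uniformly in $\la$ and $T$, so we may assume $\psi_0\in C_c^\infty$.

We first consider the class ${\cal A}_Y$ of functions $a=\varphi(e(p))Y(p)$, where $\varphi\in C_c^\infty(0,\infty)$ and $Y$ is a fixed homogeneous harmonic polynomial of degree $\ell$. By Lemma~\ref{lem:box} we may replace the left side of \eqref{goal} by $\mu_t(a)$. Clearly $|\mu_t(b)|\le\|b\|_\infty$. The same lemma at $t=0$ gives $\mu_0(b)\to\int b|\wh\psi_0|^2$ for $b\in C_c^\infty$, and hence uniformly on sets of such $b$ that are compact in the supremum norm.

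\medskip
{\it Step 1: an approximate linear equation.} Let $\gamma(e)$ be smooth on $(0,\infty)$, let $R$ be fixed, and let $\sigma=\sigma(\la)$ be a unit of time. Suppose that for each $a\in{\cal A}_Y$
\begin{equation}\label{ode}
 \mu_{t+\sigma s}(a)=\mu_t(a)-\int_0^s\mu_{t+\sigma s'}(\gamma a)\rd s'+o(1),
\end{equation}
uniformly for $0\le s\le R$ and $0\le t\le t+\sigma s\le T_0/\eta$. Since $\gamma a\in{\cal A}_Y$, we can iterate $n$ times. This gives $\sum_{j<n}\mu_t((-s\gamma)^ja)/j!$, with an error at most $R^n\|\gamma^na\|_\infty/n!+o(1)$. Letting $\la\to0$ and then $n\to\infty$, we get, with the same uniformity,
\begin{equation}\label{odesol}
 \mu_{t+\sigma s}(a)=\mu_t(\re^{-s\gamma}a)+o(1).
\end{equation}

{\it Step 2: $\ell\ge1$.} Here $\langle a\rangle=0$. By Theorem~\ref{thm:kin}, \eqref{FH} and $|\xi|=o(\la^2)$, equation \eqref{ode} holds with $\sigma=\la^{-2}$, $\gamma=\gamma_\ell$ and any $R$. If $\la^2t=\La T\le R$, then \eqref{odesol} started at time $0$ gives \eqref{goal}. If $\la^2t>R$, we start at time $t-R\la^{-2}$ and find that both sides of \eqref{goal} are bounded by $\|\re^{-R\gamma_\ell}a\|_\infty+o(1)$. Letting $R\to\infty$ proves \eqref{goal}.

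\medskip
{\it Step 3: $\ell=0$.} We use the classical Hilbert expansion of transport theory, see e.g.\ \cite{LK}. Put $h=\La^{-1/2}$. In the time variable $T$, the generator in Theorem~\ref{thm:kin} is $h^{-1}i\Xi\cdot p+h^{-2}\cL$; rounding $\e\Xi$ to $\xi$ costs only $O(1/(\eta L))$. For $a=\varphi(e(p))$ define
\[
 a_1=\frac{i\,\Xi\cdot p}{\gamma_1}\,a,\qquad a_2=-\frac{(\Xi\cdot p)^2-|\Xi|^2|p|^2/d}{\gamma_1\gamma_2}\,a .
\]
The numerators are harmonic of degrees one and two. So \eqref{FH} and \eqref{De} give
\[
 \big(h^{-1}i\Xi\cdot p+h^{-2}\cL\big)(a+ha_1+h^2a_2)=-4\pi^2|\Xi|^2D_e\,a+ih\,\Xi\cdot p\;a_2 .
\]
Apply Theorem~\ref{thm:kin} to the three fixed functions $a,a_1,a_2$ and add the results with weights $1,h,h^2$. Since $h\to0$, we obtain \eqref{ode} with $\sigma=1/\eta$, $\gamma=4\pi^2|\Xi|^2D_e$ and $R=T_0$. Then \eqref{odesol} gives \eqref{goal}.

\medskip
{\it Step 4: general $a$.} Let $\rho=\rho(e(p))$ with $\rho\in C_c^\infty(0,\infty)$ and $0\le\rho\le1$. Every polynomial is a sum of harmonic polynomials multiplied by powers of $|p|^2$. So $\rho a$ is a uniform limit of sums of functions already treated, and \eqref{goal} holds for it. Put $\vartheta=\int(1-\rho)|\wh\psi_0|^2$. Step 3 with $\Xi=0$ gives
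\[
 \bE\|(1-\rho)\psi_t\|^2\le1-\bE(\psi_t,\rho\psi_t)=\vartheta+o(1).
\]
Hence $(1-\rho)a$ contributes at most $3\|a\|_\infty\sqrt\vartheta+o(1)$ to either side of \eqref{goal}. Since $\vartheta$ can be made arbitrarily small, \eqref{goal} follows. The same approximation, applied to $\cO_0$, shows that $r(\tau)\to0$, because $\gamma_\ell>0$ for $\ell\ge1$.
\end{proof}

From now on only the finite model appears, and we drop the primes; in particular $\psi_0$ stands for $\Pi\psi_0$. We always have $\|\psi_t\|\le1$, $\|G\|\le1/\eta$ and $|v|\le K$, and the mass of $\nu$ is at most $L^d$. So every error term below is bounded by a power of $1/\la$ for all $\omega$, and to bound its expectation it suffices to bound it on an overwhelming event. We shall often use the resolvent identity
\begin{equation}\label{res}
 G^+-G=-\la v\,G^+B_yG=-\la v\,GB_yG^+ .
\end{equation}

\section{Proof of Theorem \ref{thm:kin}}\label{sec:kin}

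\subsection{Integration by parts}

Let $A=U_\xi a(p)$ and $C_y=i[B_y,A]$. Since $a$ has compact support, $A=\Pi A\Pi$ for small $\la$. Therefore
\[
 \partial_t(\psi_t,A\psi_t)=(\psi_t,i[H_0,A]\psi_t)+\la\int v\,(\psi_t,C_y\psi_t)\,(\omega-\nu)({\rm d}u).
\]
Here $i[H_0,A]=iU_\xi(\xi\cdot p+\frac12\xi^2)a(p)$, and the term $\xi^2$ contributes $O(\la^4/\eta)$ after integration in time. Let $\phi_u(t)=D_u\psi_t$ be the wave scattered by the extra obstacle. By \eqref{mecke},
\begin{equation}\label{ibp}
 \mu_t(a)-\mu_0(a)-\int_0^t\mu_s(i\xi\cdot p\,a)\rd s=\bE(J_1+J_2+J_3)+O(\la^2\La),
\end{equation}
where $J_1,J_2,J_3$ are the integrals $\la\int_0^t{\rm d}s\int\nu({\rm d}u)\,v\,(\cdots)$ of
\[
 (\psi,C_y\phi_u),\qquad(\phi_u,C_y\psi),\qquad(\phi_u,C_y\phi_u),
\]
respectively. We estimate them on the intersection of $\Omega_0$ with the event of Theorem~\ref{thm:loc}(i).

\subsection{Replacing the resolvent by its mean}

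For a function of $t\ge0$ put $\wt f(z)=i\int_0^\infty\re^{izt}f(t)\rd t$. Plancherel's theorem reads $\int|\wt f(E+i\eta)|^2\rd E=2\pi\int_0^\infty\re^{-2\eta t}|f(t)|^2\rd t$. Define
\[
 w_y(t)=i\int_0^t\big(\bE\,\re^{-i(t-s)H}\big)\Pi B_y\psi_s\rd s .
\]
Then $\wt\psi=G\psi_0$ and, by \eqref{res},
\begin{equation}\label{lap}
 \wt\phi_u=-\la v\,G^+B_y\wt\psi,\qquad\wt w_y=\bar GB_y\wt\psi .
\end{equation}

For a family of functions $f_y(t,x)$ we use the norm
\[
 \tri f\tri^2=\sup_x\int_\T{\rm d}y\int_0^\infty\re^{-2\eta t}|f_y(t,x+y)|^2\rd t .
\]
For the constant family $\psi$ we have $\tri\psi\tri\le\eta^{-1/2}$. If $\check a$ is the convolution kernel of $a(p)$, then
\[
 |C_y(x+y,x'+y)|=|B(x)-B(x')|\,|\check a(x-x')| .
\]
This does not depend on $y$, and its integral over $x,x'$ is bounded. The Schwarz inequality in $(y,t)$ therefore gives
\begin{equation}\label{bil}
 \int_0^{T_0/\eta}{\rm d}t\int_\T{\rm d}y\;|(f_y,C_yf'_y)|\le C\,\tri f\tri\,\tri f'\tri .
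\end{equation}

Suppose that $\wt f_y=X_y(z)B_y\wt\psi$, where $|X_y(z)|_\infty\le b$ for all $y$ and $E$. Then $|\wt f_y(z,x)|\le b\,(|B|*|\wt\psi(z)|)(y)$ for all $x$. Young's inequality and Plancherel's theorem give $\tri f\tri\le Cb\,\eta^{-1/2}$. Thus \eqref{lap} and Theorem~\ref{thm:loc}(i) imply, for each $v$,
\[
 \tri\phi\tri\prec\la|v|\,\La\,\eta^{-1/2},\qquad\tri\phi+\la vw\tri\prec\la|v|\,\beta\La^2\,\eta^{-1/2}.
\]
We insert these bounds in \eqref{bil}. Since $\la^2/\eta=\La$ and $\bE|v|^3<\infty$,
\begin{equation}\label{J13}
 J_3\prec\la\La^3,\qquad J_1=-m\la^2\int_0^t\Big(\psi_s,\int_\T C_yw_y(s)\rd y\Big)\rd s+O_\prec(\beta\La^3).
\end{equation}

\subsection{The collision operator}

Put
\[
 F_p(q)=|\wh B(p-q)|^2[a(q)-a(p)],\qquad\theta_a(p)=\int\frac{F_p(q)\rd q}{e(q)-e(p)-i0}.
\]
As $a\in C_c^\infty$, the functions $F_p$, $p\in\R^d$, form a bounded subset of the Schwartz space. We claim that
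\[
 R(s):=\int_\T C_yw_y(s)\rd y-iU_\xi\,\theta_a(p)\psi_s
\]
is negligible. By \eqref{lap}, and by \eqref{avg} applied to $B_yA\bar GB_y$ and to $B_y\bar GB_y$,
\[
 \wt R(z)=iU_\xi\Big[\int_\Gamma F_p(q)g_z(q)\rd q-\theta_a(p)\Big]\wt\psi(z).
\]
Let $N_E=\min\{1,|H_0-E|\}$. Theorem~\ref{thm:loc}(ii) with $E'=e(p)$ and the inequality $\sqrt x\le\beta^{1/2}+\beta^{-1/2}x$ give
\[
 \|\wt R\|\prec(\beta\La^3+\beta^{1/2})\|\wt\psi\|+\beta^{-1/2}\|N_E\wt\psi\| .
\]
From $(H_0-z)\wt\psi=\psi_0-\la\Pi V\wt\psi$ we get
\[
 \|N_E\wt\psi\|\le\big\|\min\{1,|H_0-E|^{-1}\}\psi_0\big\|+\|\la V\|_\infty\|\wt\psi\| .
\]
In $L^2({\rm d}E)$, the first term on the right has norm at most $2\le\beta\eta^{-1/2}$, and $\|\wt\psi\|$ has norm at most $C\eta^{-1/2}$. By \eqref{Vsup}, the norm of $\|\wt R\|$ in $L^2({\rm d}E)$ is thus $O_\prec((\beta\La^3+\beta^{1/2})\eta^{-1/2})$. Plancherel's theorem and the Schwarz inequality yield
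\[
 \la^2\int_0^{T_0/\eta}\|R(s)\|\rd s\prec{\cal E}:=\beta\La^4+\beta^{1/2}\La .
\]
Since $\theta_a$ is bounded by \eqref{hold}, we conclude from \eqref{J13} and \eqref{m} that
\begin{equation}\label{J1}
 J_1=-i\la^2\int_0^t(\psi_s,U_\xi\theta_a(p)\psi_s)\rd s+O_\prec({\cal E}).
\end{equation}

Next, $C_y^*=i[B_y,A^*]$ and $A^*=U_{-\xi}\,a^*(p)$ with $a^*=\overline{a(\cdot-\xi)}$. So $J_2$ is the complex conjugate of the term $J_1$ formed with $(-\xi,a^*)$. The functions $a^*$ stay in a bounded subset of $C_c^\infty$, so \eqref{J1} applies and gives
\[
 J_2=i\la^2\int_0^t\big(\psi_s,U_\xi\,\overline{\theta_{a^*}(p+\xi)}\,\psi_s\big)\rd s+O_\prec({\cal E}).
\]
For $|p|\le P$, the bounds \eqref{hold} and $|\xi|\le\la^2$ show that
\[
 \overline{\theta_{a^*}(p+\xi)}=\int\frac{F_p(q-\xi)\rd q}{e(q)-e(p+\xi)+i0}=\int\frac{F_p(q)\rd q}{e(q)-e(p)+i0}+O_\prec(\la).
\]
Finally, $-i(x-i0)^{-1}+i(x+i0)^{-1}=2\pi\delta(x)$. Hence
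\[
 J_1+J_2=\la^2\int_0^t\big(\psi_s,U_\xi(\cL a)(p)\psi_s\big)\rd s+O_\prec({\cal E}).
\]
Together with \eqref{ibp} and \eqref{J13}, this proves Theorem~\ref{thm:kin}. \qed

\section{Proof of Theorem \ref{thm:loc}}\label{sec:loc}

The three steps of this section correspond to those of the local law in \cite{BDH2}. Bounds such as \eqref{sand} below go back to \cite{SSW,Bo}. The idea of proving them by matrix concentration is from \cite{BDH1}.

\subsection{A priori bounds}

Fix $E\in\R$ and put
\[
 \eta'=\la^2P^d,\qquad z'=E+i\eta',\qquad S=|H_0-z'|^{1/2}\ \text{ on }\cH .
\]
The columns of the kernel of $S^{-1}$ have squared norm $J=\int_\Gamma|e(q)-z'|^{-1}\rd q$, and $J\le P^{d-1}$ by \eqref{one}.

\begin{lemma}\label{lem:L4}
For $w\in\cH$ we have $\|w\|_\infty\le J^{1/2}\|Sw\|$ and $\|w\|_4\prec\la^{-1/4}\|Sw\|$.
\end{lemma}

\begin{proof}
The first bound is the Schwarz inequality. For the second we use the usual bilinear argument of restriction theory. Let $\|Sw\|=1$. Then $\|w\|_4^4=L^{-d}\sum_k|c(k)|^2$, where $k\in\Z^d/L$, $|k|\le2P$, and
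\[
 c(k)=\int_\Gamma\wh w(q)\,\overline{\wh w(q-k)}\rd q .
\]
Since $|c(k)|\le\|w\|^2\le\la^{-2}$, the region $|k|\le\la$ contributes at most $C\la^{d-4}\le C\la^{-1}$. For $|k|>\la$, the Schwarz inequality and \eqref{two} give
\[
 |c(k)|^2\prec\la^{-1}\int_\Gamma|\wh{Sw}(q)|^2\,|\wh{Sw}(q-k)|^2\rd q .
\]
So this region contributes $O_\prec(\la^{-1})$.
\end{proof}

\begin{lemma}\label{lem:apriori}
For each $E$, on an overwhelming event, $\|SGS\|\prec\La$ and
\[
 |G|_\infty\prec\La,\qquad\sup_x\big(\|G(x,\cdot)\|_4+\|G(\cdot,x)\|_4\big)\prec\la^{-1/4}\La .
\]
\end{lemma}

\begin{proof}
Let $Z(u)=\la vS^{-1}B_yS^{-1}$. The first bound of Lemma~\ref{lem:L4} gives $\|Z(u)\|\le\beta J\|B\|_1\le1/P$. By \eqref{avg},
\[
 \Big\|\int Z^2\rd\nu\Big\|\le\la^2\|S^{-1}\|^2\,\|\wh B\|_\infty^2J\le C\la^2J/\eta'\le C/P .
\]
The dimension of $\cH$ is polynomial in $1/\la$. So Lemma~\ref{lem:poisson}(ii) shows that
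\begin{equation}\label{sand}
 \|S^{-1}\la VS^{-1}\|\le\tfrac12
\end{equation}
on an overwhelming event. The operator $S^{-1}(H_0-z')S^{-1}$ is unitary. Therefore $G'=(H-z')^{-1}$ satisfies
\[
 \|SG'S\|\le2,\qquad\eta'\|G'S\|^2=\|\im SG'S\|\le2 .
\]
To pass from $z'$ to $z$, write the resolvent identity as
\[
 G=G'+(z-z')\,G'^*\,\frac{H-\overline{z'}}{H-z}\,G' .
\]
The quotient has norm at most $\eta'/\eta$. Hence $\|SGS\|\le2+2\eta'/\eta\prec\La$.

Now $SG=(SGS)S^{-1}$, so every column $w=G(\cdot,x)$ satisfies $\|Sw\|\le J^{1/2}\|SGS\|\prec\La$. The same holds for $G^*$. Lemma~\ref{lem:L4} gives the remaining bounds.
\end{proof}

\subsection{Concentration: proof of part (i)}

By \eqref{res}, $|G^+-G|_\infty\le\beta\|B\|_1|G|_\infty|G^+|_\infty$. Since $\beta\La$ is a positive power of $\la$, it follows that
\begin{equation}\label{plus}
 |G|_\infty\prec\La\quad\Longrightarrow\quad|G^+|_\infty\prec\La,\quad|G^+-G|_\infty\prec\beta\La^2\quad\text{for all }u .
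\end{equation}

Fix $E,x,x'$. Let $F=G(x,x')$, $f_1=|G(x,\cdot)|$ and $f_2=|G(\cdot,x')|$. Using \eqref{res} twice,
\[
 G^+-G=-\la v\,GB_yG+\la^2v^2\,GB_yG^+B_yG .
\]
On the event of Lemma~\ref{lem:apriori} we have $\la|v|\,|G^+|_\infty\le1$ by \eqref{plus}, so
\[
 |D_uF|\le\la|v|\,\Big[|B|*(f_1f_2)+(|B|*f_1)(|B|*f_2)\Big](y).
\]
The inequalities of Young and H\"older give
\[
 \Big(\int|D_uF|^2\rd\nu\Big)^{1/2}\le C\la\,\|f_1\|_4\|f_2\|_4\prec\la^{1/2}\La^2\le\beta\La^2 .
\]
Also $\sup_u|D_uF|\prec\beta\La^2$ by \eqref{plus}. Lemma~\ref{lem:poisson}(i) now bounds every moment: $(\bE|F-\bE F|^n)^{1/n}\le C_nP^c\beta\La^2$, with $c$ independent of $n$. By Markov's inequality, at the price of one more factor $P$,
\begin{equation}\label{conc}
 G(x,x')-\bar G(x,x')\prec\beta\La^2
\end{equation}
on an overwhelming event.

For every $\omega$, the derivatives of $G(x,x')$ in $x$, $x'$ and $E$ are $O_\prec(\eta^{-2})$. A union bound over a grid of spacing $\la^6$ thus makes \eqref{conc} simultaneous in $x,x'\in\T$ and $|E|\le1/\la$. For $|E|>1/\la$ we use that $\|H\|\le P^2$ on $\Omega_0$. It gives $|G|_\infty\prec\la$ on $\Omega_0$, hence $|\bar G|_\infty\prec\la$, and \eqref{conc} holds for these $E$ too.

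Lemma~\ref{lem:apriori} implies $|\bar G|_\infty\prec\La$ for all $E$. So on one overwhelming event we have, for all $E$, both \eqref{conc} and $|G|_\infty\prec\La$. With \eqref{plus} this proves part (i).

\subsection{The mean resolvent: proof of part (ii)}

Define, for all $p\in\R^d$,
\[
 \Sigma(p)=m\int_\Gamma|\wh B(p-q)|^2g_z(q)\rd q .
\]
Since $\im G\ge0$, we have $\im\Sigma\ge0$. The bound on $\|SGS\|$ gives $g_z(q)\prec\La|e(q)-z'|^{-1}+\la$, where $\la$ accounts for the exceptional event. Hence
\begin{equation}\label{Sig}
 |\Sigma|+|\nabla\Sigma|\prec\La .
\end{equation}

Take the expectation of $(H_0-z)G+\la\Pi VG=\Pi$. By \eqref{mecke} and \eqref{res},
\[
 \bE\,\la VG=-\la^2\,\bE\int v^2B_yG^+B_yG\rd\nu .
\]
If $G^+$ is replaced by $\bar G$, this becomes $-\la^2\Sigma(p)\bar G$, by \eqref{avg}. By part (i), the kernel of $\int v^2B_y(G^+-\bar G)B_y\rd\nu$ is $O_\prec\big(\beta\La^2(|B|*|B|)(x-x')\big)$. So this operator has norm $O_\prec(\beta\La^2)$. Since $\la^2\|G\|\le\La$, we obtain
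\begin{equation}\label{sce}
 g_z(q)=M(q)\big(1+O_\prec(\beta\La^3)\big)\ \text{ on }\Gamma,\qquad M(q):=\frac1{e(q)-z-\la^2\Sigma(q)} .
\end{equation}

We do not have to solve this equation. It is enough to freeze $\Sigma$ along each ray. For $q\neq0$ let
\[
 q_E=\sqrt{2\max\{E,0\}}\;\frac q{|q|},\qquad\zeta=z+\la^2\Sigma(q_E).
\]
Then $\zeta$ depends only on $q/|q|$, $\im\zeta\ge\eta$ and $\zeta-E\prec\la^2\La$. Also $|q-q_E|^2\le2|e(q)-E|$. From $|M|\le1/\eta$ and \eqref{Sig} we get $|M|\,|e(q)-E|\prec\La^2$, and therefore $|M|\,|q-q_E|\prec\La\eta^{-1/2}$. Consequently
\[
 M(q)\,(e(q)-\zeta)-1=\la^2M(q)\big(\Sigma(q)-\Sigma(q_E)\big)\prec\la^2\La^2\eta^{-1/2}\le\beta\La^3 .
\]
In particular $\int_{|q|\le P}|M|\prec1$, by \eqref{one}. As $\nabla M\prec\eta^{-2}$ for $|q|\le2P$, the sums of $|M|$ and $FM$ over $\Gamma$ may be replaced by integrals. Thus \eqref{sce} gives
\[
 \int_\Gamma Fg_z\rd q=\int_{|q|\le P}\frac{F(q)\rd q}{e(q)-\zeta}+O_\prec(\beta\La^3)=I_F(\zeta)+O_\prec(\beta\La^3),
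\]
where the last step uses the rapid decay of $F$. Finally, by \eqref{hold},
\[
 I_F(\zeta)-I_F(E'+i0)\prec\la\La^{1/2}+\min\{1,|E-E'|\}^{1/2}.
\]
This proves part (ii), and completes the proof of Theorem~\ref{main}. \qed

\appendix
\section{Proof of Lemma \ref{lem:int}}

For any number $\zeta$ with $\im\zeta\ge\eta$,
\begin{equation}\label{log}
 \int_0^{5P^2}\frac{{\rm d}e}{|e-\zeta|}\le C|\log\la| .
\end{equation}
In polar coordinates $q=\sqrt{2e}\,n$ we have ${\rm d}q=(2e)^{d/2-1}\rd e\rd n$, and \eqref{one} follows.

The bound \eqref{two} is a variant of the first estimate in \cite[Lemma A.1]{ESY}. To prove it, write $q=(s,q_\perp)$, with $s$ the component along $k$, and let $\varrho=\frac12|q_\perp|^2$. After integration over the direction of $q_\perp$, the measure ${\rm d}q$ becomes $C|q_\perp|^{d-3}\rd s\rd\varrho\le CP^{d-3}\rd s\rd\varrho$, since $d\ge3$. The map
\[
 (s,\varrho)\mapsto\big(e(q),e(q-k)\big)=\big(\tfrac12s^2+\varrho,\ \tfrac12(s-|k|)^2+\varrho\big)
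\]
is injective with Jacobian $|k|$. Now apply \eqref{log} in each of the two new variables.

For \eqref{hold} it suffices to treat one ray. Let $h(e)=(2e)^{d/2-1}F(\sqrt{2e}\,n)$ for $e>0$ and $h(e)=0$ otherwise. The function $r\mapsto r^{d-2}F(rn)$ is Lipschitz, rapidly decaying, and zero at $r=0$. So $h$ is integrable and H\"older continuous of order $\frac12$ on $\R$, uniformly in $n$ and $F$. Its Cauchy transform ${\cal C}(\zeta)=\int h(e)(e-\zeta)^{-1}\rd e$ satisfies
\[
 |{\cal C}'(\zeta)|=\Big|\int_\R\frac{h(e)-h(\operatorname{Re}\zeta)}{(e-\zeta)^2}\rd e\Big|\le C(\im\zeta)^{-1/2}.
\]
Join $\zeta$ to $\zeta'$ by a path that goes up by $|\zeta-\zeta'|$, across, and down again. Integrating along it gives $|{\cal C}(\zeta)-{\cal C}(\zeta')|\le C|\zeta-\zeta'|^{1/2}$. Since $|{\cal C}|\le\|h\|_1$ for $\im\zeta\ge1$, the function ${\cal C}$ is also bounded. Integration over $n$ proves \eqref{hold}. \qed

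\begin{thebibliography}{99}

\bibitem{AS} S. Aida, D. Stroock, {\sl Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities}, Math. Res. Lett. {\bf 1} (1994), 75--86.

\bibitem{BDH1} A. Black, R. Drogin, F. Hern\'andez, {\sl Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.

\bibitem{BDH2} A. Black, R. Drogin, F. Hern\'andez, {\sl Self-consistent equations and quantum diffusion for the Anderson model}, arXiv:2506.06468.

\bibitem{Bo} J. Bourgain, {\sl On random Schr\"odinger operators on $\Z^2$}, Discrete Contin. Dyn. Syst. {\bf 8} (2002), 1--15.

\bibitem{BC} Y. Bruned, V. Clarisse, {\sl A new perspective on the Erd\H os--Salmhofer--Yau algorithm}, arXiv:2612.35370.

\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, {\sl Delocalization and diffusion profile for random band matrices}, Commun. Math. Phys. {\bf 323} (2013), 367--416.

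\bibitem{ESY} L. Erd\H os, M. Salmhofer, H.-T. Yau, {\sl Quantum diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math. {\bf 200} (2008), 211--277. We refer to the version arXiv:math-ph/0512014.

\bibitem{ESY2} L. Erd\H os, M. Salmhofer, H.-T. Yau, {\sl Quantum diffusion of the random Schr\"odinger evolution in the scaling limit II. The recollision diagrams}, Commun. Math. Phys. {\bf 271} (2007), 1--53.

\bibitem{EY} L. Erd\H os, H.-T. Yau, {\sl Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation}, Commun. Pure Appl. Math. {\bf 53} (2000), 667--735.

\bibitem{Gao} Y. Gao, {\sl Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model}, arXiv:2612.44282.

\bibitem{H1} F. Hern\'andez, {\sl Quantum diffusion via an approximate semigroup property}, arXiv:2206.12998.

\bibitem{H2} F. Hern\'andez, {\sl Lecture notes on quantum diffusion and random matrix theory}, arXiv:2511.04380.

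\bibitem{KP} H. Kesten, G. Papanicolaou, {\sl A limit theorem for stochastic acceleration}, Commun. Math. Phys. {\bf 78} (1980), 19--63.

\bibitem{KR} T. Komorowski, L. Ryzhik, {\sl Diffusion in a weakly random Hamiltonian flow}, Commun. Math. Phys. {\bf 263} (2006), 277--323.

\bibitem{LK} E. Larsen, J. Keller, {\sl Asymptotic solution of neutron transport problems for small mean free paths}, J. Math. Phys. {\bf 15} (1974), 75--81.

\bibitem{LP} G. Last, M. Penrose, {\sl Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{RS} M. Reed, B. Simon, {\sl Methods of Modern Mathematical Physics II}, Academic Press, 1975.

\bibitem{SSW} W. Schlag, C. Shubin, T. Wolff, {\sl Frequency concentration and location lengths for the Anderson model at small disorders}, J. Anal. Math. {\bf 88} (2002), 173--220.

\bibitem{Sp} H. Spohn, {\sl Derivation of the transport equation for electrons moving through random impurities}, J. Stat. Phys. {\bf 17} (1977), 385--412.

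\bibitem{Tr} J. Tropp, {\sl User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. {\bf 12} (2012), 389--434.

\end{thebibliography}
\end{document}
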